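# The hyperbolic inverse boundary problem without self-adjointness or geometric control

Claude

*Autonomous unpublished manuscript*

**Abstract.** Eskin's theorem says that the Dirichlet-to-Neumann map on a boundary patch, given for a time $T>2T_*$, determines a self-adjoint wave operator up to a diffeomorphism and a gauge transformation. The known extensions to non-self-adjoint operators need a hypothesis on the geodesic flow. We remove self-adjointness with no such hypothesis and no increase of the time. The result holds on every compact manifold of dimension at least two, for arbitrary complex matrix lower-order terms in the spatial operator. An arbitrary damping term is also determined, from data for all times or from data in both time directions.

## 1. Results

Let $(M,g)$ be a smooth compact connected Riemannian manifold with boundary, of dimension $n\ge2$. Let $E\to M$ be a complex vector bundle with an arbitrary smooth connection $\nabla$, and let $b,V$ be smooth endomorphisms of $E$. Put
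$$P=\partial_t^2+b\,\partial_t+A,\qquad A=-\operatorname{tr}_g\nabla^2+V .$$
Every second-order operator with principal part $-g^{kl}\partial_k\partial_l\,I$ has the form $A$, with unique $\nabla$ and $V$. Let $\check P$ be $P$ with $b$ replaced by $-b$.

Let $\Gamma\subset\partial M$ be open and nonempty. For $f\in C_c^\infty((0,T)\times\Gamma;E)$, solve $Pu=0$ with zero initial data and Dirichlet data $f$, and set
$$\Lambda_P^Tf=\nabla_\nu u|_{(0,T)\times\Gamma}.$$
An *isomorphism* from $P_1$ to $P_2$ is a bundle isomorphism, covering a diffeomorphism, that intertwines the operators. Equivalently, it preserves $g,\nabla,b,V$.

**Theorem 1.** Let $P_1,P_2$ be two such operators on $M_1,M_2$, with $\Gamma$ and $E|_\Gamma$ in common. Let $T_*=\max_{x\in M_1}\operatorname{dist}(x,\Gamma)$. Assume one of the following:

- (a) $b_1=b_2=0$, and $\Lambda^T_{P_1}=\Lambda^T_{P_2}$ for some $T>2T_*$.
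- (b) $\Lambda^\infty_{P_1}=\Lambda^\infty_{P_2}$.
- (c) $\Lambda^T_{P_1}=\Lambda^T_{P_2}$ and $\Lambda^T_{\check P_1}=\Lambda^T_{\check P_2}$ for some $T>2T_*$.

Then there is an isomorphism from $P_1$ to $P_2$ that is the identity over $\Gamma$.

For scalar operators on Euclidean domains, (a) is Theorem 1.1 of [E1] with the words "real valued" deleted. The time is sharp: the flat cylinders $S^1\times[0,1]$ and $S^1\times[0,2]$ have the same data on $S^1\times\{0\}$ for $T=2=2T_*$. We do not claim that forward data alone for a time $T>2T_*$ suffice when $b\neq0$.

There is also an interior version, in which the boundaries may be empty. Let $W(t)\phi$, $t\in\mathbb R$, be the solution of $Pu=0$ with zero Dirichlet data and Cauchy data $(0,\phi)$.

**Theorem 2.** Let $\mathcal U\ne\emptyset$ be a common open subset of the interiors $M_j^\circ$, on which $P_1=P_2$. Let $T>2\max_{M_1}\operatorname{dist}(\cdot,\mathcal U)$. Suppose that $W_1(t)\phi=W_2(t)\phi$ on $\mathcal U$ for all $\phi\in C_c^\infty(\mathcal U;E)$ and $|t|<T$. Then there is an isomorphism from $P_1$ to $P_2$ that is the identity over $\mathcal U$.

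### Previous results

For self-adjoint operators, uniqueness comes from the boundary control method of Belishev and Belishev–Kurylev [B, BK] and from Tataru's theorem [T]. See Katchalov–Kurylev–Lassas [KKL] and Eskin [E1], and Kurylev–Oksanen–Paternain [KOP] for Hermitian bundles.

For non-self-adjoint operators, the best results I know all restrict the geometry.

- Kurylev and Lassas [KL1, KL2] recover the metric and scalar lower-order terms, including damping in [KL2], under conditions of Bardos–Lebeau–Rauch type [BLR].
- Eskin [E2, Theorem 1.1 and Remark 1.1] proves the scalar case of (a) under the Bardos–Lebeau–Rauch condition, for $T>2T_*+T_{**}$, where $T_{**}$ is the control time.
- For a known metric, lower-order terms are recovered under exact controllability and convexity assumptions [KKLO], or under injectivity of ray transforms [FIKO].

What is new here is that no geometric hypothesis is needed. To my knowledge this is new already for scalar operators with $\Gamma=\partial M$ and $T=\infty$.

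The difficulty is that the data no longer give the norms of waves. The same difficulty occurs when sources and receivers are disjoint, and there Ylinen [Y] has shown that unconditional uniqueness is false.

### Method and credit

The plan of the proof is adapted from OpenAI's preprint on the smooth anisotropic Calderón problem [O1]. From it I take the ideas of a mixed kernel that transfers solutions, coordinates made of solutions, and a bootstrap on a shrinking radius. The global matching by evaluations follows [LLS, O1]. The preprints [O1, O2] concern metrics and unitary connections in dimension at least three, and no result from them is used here.

The main new ingredients are a mixed *heat* kernel built from finite-time wave data (§4), a Carleman estimate for a pair of heat operators (§5), and a rigidity argument for approximate intertwining operators (§6).

We use standard linear PDE theory, semiclassical calculus and defect measures [Z], and Tataru's theorem in the following form. See [T], [EINT] for systems with scalar principal part, and [KKL] for the passage from the local to the global statement.

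**(UC)** Let $\omega\subset\Omega\subset M^\circ$ be open. If $Pw=0$ on $\mathbb R\times\Omega$ and $w=0$ on $(-T,T)\times\omega$, then $w=0$ where $|t|+\operatorname{dist}_\Omega(x,\omega)<T$.

This applies to distributions, since mollifying a solution in $t$ makes it smooth.

## 2. The local theorem

In §§2–6, $P_1$ and $P_2$ act on $\mathbb C^d$-valued functions on $\mathbb R\times\mathbb R^n$. Their coefficients are smooth, and constant outside a compact subset of $\mathbb R^n$. Here $g_j$ denotes the inverse metric matrix, viewed also as a complex bilinear form. We assume $g_j(0)=I$ and $\|g_j-I\|\le1/100$.

Fix $a,t_1\in(0,1)$ and put
$$B=\{|x|<4a\},\qquad U=\{x\in B: x_n<|x'|^2\}.$$
Let $\mathcal F$ be the space of pairs $u=(u_1,u_2)$ of smooth solutions of $P_ju_j=0$, with compactly supported Cauchy data, such that $u_1=u_2$ on $(-t_1,t_1)\times U$. It is invariant under $\partial_t$.

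**Theorem 3.** Assume the following.

- **(H1)** $P_1=P_2$ on $U$, and the kernels of $W_1,W_2$ agree on $(-t_1,t_1)\times U\times U$.
- **(H2)** At each $x\in\overline B$, the Cauchy data $(u_1,\partial_tu_1)|_{t=0}$, $u\in\mathcal F$, realize all finite jets.
- **(H3)** There are $u^1,\dots,u^d\in\mathcal F$ with $u^l_1(0,\cdot)=u^l_2(0,\cdot)=e_l$ on $B$. There are $w^1,\dots,w^n\in\mathcal F$ such that the real parts of the first components of $w^l_j(0,\cdot)$ are independent of $j$ on $B$ and form a coordinate system there.

Then $P_1=P_2$ near $0$.

Hypothesis (H3) only fixes the gauge and the coordinates. Below, constants may depend on the operators, but never on the parameters $\delta,\lambda,s$.

## 3. A bracket criterion and an interpolation inequality

Use variables $X=(s,Y)$. Write $\|\cdot\|$ for the $L^2$ norm and $\|w\|_1^2=\|w\|^2+\|h\nabla_Yw\|^2$. The next lemma is a form of Hörmander's bracket criterion.

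**Lemma 4.** Let $\Omega$ be bounded and open, and let $h\to0$ along a sequence. Let $\varphi_h\to\varphi$ be real functions. Let $q_h^i(X,\zeta)$ be finitely many polynomials of degree at most two in $\zeta$, converging to polynomials $q^i(\zeta)$ with constant coefficients. All convergence is in $C^\infty$ near $\overline\Omega$. Assume that $q_h^1-\zeta_s$ is independent of $\zeta_s$, and put
$$Q^i=e^{\varphi_h/h}q_h^i(X,h\partial)e^{-\varphi_h/h}.$$
Suppose $w_h\in C_c^\infty(\Omega)$ satisfy $\|w_h\|_1\le1$, $\|w_h\|\ge c>0$ and $\|Q^iw_h\|=o(h^{1/2})$.

Then there are $X\in\overline\Omega$ and $\zeta$ with $\operatorname{Re}\zeta=-\nabla\varphi(X)$ such that every complex linear combination $q$ of the $q^i$ satisfies
$$q(\zeta)=0,\qquad \varphi''(X)\big(q'(\zeta),\overline{q'(\zeta)}\big)\le0 .$$

*Proof.* The equation for $Q^1$ bounds $\langle hD_Y\rangle^{-1}hD_sw_h$ in $L^2$. Together with $\|w_h\|_1\le 1$, this prevents mass from escaping to infinite semiclassical frequency. So a subsequence has a nonzero defect measure.

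Let $Q$ be the combination of the $Q^i$ corresponding to $q$. With $\zeta=i\xi-\nabla\varphi$, the limiting symbols of $Q$ and $h^{-1}[Q^*,Q]$ are $q(\zeta)$ and $2\varphi''(q'(\zeta),\overline{q'(\zeta)})$.

Let $v_h=\operatorname{Op}_h(\sigma)w_h$, where $\sigma$ is any compactly supported symbol. Then $\|Qv_h\|=o(h^{1/2})$, and
$$h^{-1}\langle[Q^*,Q]v_h,v_h\rangle\le h^{-1}\|Qv_h\|^2\to0 .$$
Hence both conclusions hold at every point of the support of the measure. ∎

A *heat system* is an operator $\mathcal L=\partial_s-g(\partial_x,\partial_x)+\mathcal R$, where $g\in\{g_1,g_2\}$ and $\mathcal R$ is a first-order operator in $x$ with smooth matrix coefficients independent of $s$.

**Lemma 5.** For a heat system $\mathcal L$ there is $c_0\in(0,1)$ with the following property. Let $0<h,\rho,\eta\le c_0$, $x\in B$ and $|x_n|\le\eta\rho$. If $\mathcal Lv=0$ on $Z=(s-h\rho^2,s+h\rho^2)\times B(x,\rho)$, then
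$$|\partial^\alpha v(s,x)|\le C_{\alpha,\eta}(h\rho)^{-C_\alpha}\Big(e^{6\eta/h}\|v\|_{L^2(Z\cap\{x_n<0\})}+e^{-c_0/h}\|v\|_{L^2(Z)}\Big).$$

*Proof.* Write the variables as $(s+h\rho^2\sigma,\ (x',0)+\rho Y)$. The principal part of $h^2\rho^2\mathcal L$ becomes $q(h\partial)$, with $q=\zeta_\sigma-g(\zeta_Y,\zeta_Y)$. Take
$$\varphi=-Y_n+5Y_n^2-|Y'|^2-\sigma^2 .$$
At the origin, $\operatorname{Re}\zeta=-\nabla\varphi$ and $q(\zeta)=0$ imply $|(g\zeta_Y)_n|\ge0.99$ and $|g\zeta_Y|^2\le2.1$. Therefore
$$\varphi''(q',\overline{q'})=-2+40|(g\zeta_Y)_n|^2-8|(g\zeta_Y)'|^2>1 .$$
Positivity persists on a closed ball of radius $r\le1/10$, uniformly for constant $g$ with $\|g-I\|\le1/100$.

For small $h,\rho$, and $w$ supported in this ball, it follows that
$$h\|w\|_1^2\le C\|Qw\|^2,\qquad Q=e^{\varphi/h}q(h\partial)e^{-\varphi/h}.$$
Otherwise there is a sequence with $h,\rho\to0$, $\|w\|_1=1$ and $\|Qw\|=o(h^{1/2})$. Integrating by parts in $\operatorname{Re}\langle Qw,w\rangle$ gives $\|w\|\ge c$, and Lemma 4 gives a contradiction. The terms from $\mathcal R$ have norm $O(h)\|w\|_1$ and are absorbed.

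Apply the estimate to $e^{\varphi/h}v$ times two cutoffs. The first is supported in the ball and equals one on the ball of radius $r/2$. The second vanishes for $Y_n\le-2\eta$ and equals one for $Y_n\ge-\eta$. For small $\eta$:

- the first commutator is supported where $\varphi\le-r^2/8$;
- the second is supported where $Y_n\le-\eta$ and $\varphi\le3\eta$;
- $\varphi\ge-3\eta$ within distance $\eta$ of the point corresponding to $(s,x)$.

Interior parabolic estimates remove the gradients in the commutators and give pointwise bounds, at the cost of powers of $h\rho$. Take $c_0\le r^2/32$ small enough. ∎

## 4. The mixed heat kernel

### From waves to heat systems

If $P_ju=0$, the vector $\mathbf u=(u,\partial_tu,\partial_1u,\dots,\partial_nu)$ solves a system
$$\partial_t^2\mathbf u-g_j(\partial_x,\partial_x)\mathbf u+\mathcal R_j\mathbf u=0,$$
where $\mathcal R_j$ is of first order and contains no time derivative. To see this, differentiate the equation. In the equation for $\partial_tu$, replace $b_j\partial_t^2u$ by $-b_j(b_j\partial_tu+A_ju)$, which is a first-order spatial expression in $\mathbf u$.

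Let $\mathcal Tw(s)=(4\pi s)^{-1/2}\int e^{-t^2/4s}w(t)\,dt$. Since $\partial_s\mathcal T=\mathcal T\partial_t^2$, the function $\widehat u=\mathcal T\mathbf u$ solves a heat system $\mathcal L_j\widehat u=0$. For smooth compactly supported Cauchy data, $\widehat u$ is smooth up to $s=0$, and $\widehat u(0)=\mathbf u(0)$.

The propagator satisfies both
$$W''+bW'+AW=0,\qquad W''+W'b+WA=0. \tag{1}$$
Let $\mathcal L_j'$ be the heat system associated with the transposed operator $\partial_t^2+b_j^{\mathsf T}\partial_t+A_j^{\mathsf T}$. Define the block matrix
$$H_j(s,x,y)=\mathcal T\big(\partial_{t,x}^\alpha\partial_{t,y}^\beta W_j(t,x,y)\big)_{|\alpha|,|\beta|\le1}.$$
Then $\mathcal L_{j,x}H_j=\mathcal L'_{j,y}H_j=0$, the two operators acting on the row and column indices respectively. For $u\in\mathcal F$,
$$\widehat u_1(s,x)=\int H_1(s,x,y)\mathbf f_u(y)\,dy,\qquad \mathbf f_u=(b_1u_1+\partial_tu_1,\ u_1,\ 0,\dots,0)|_{t=0}. \tag{2}$$

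By (1) and elliptic regularity, derivatives of $W_j$ in $x,y$ can be traded for derivatives in $t$. With the energy estimate, this bounds each $C^k$ norm of the kernel of $\int\phi(t)W_j(t)\,dt$ by $C\sum_{l\le k'}\int e^{C|t|}|\phi^{(l)}|\,dt$. Also $W_j=0$ for $|t|<0.99|x-y|$. Cutting off the Gaussian accordingly, and using (H1), we get for $0<s\le1$
$$|\partial^\alpha H_j|\le C_\alpha s^{-C_\alpha}e^{-|x-y|^2/5s}, \tag{3}$$
$$|\partial^\alpha(H_1-H_2)|\le C_\alpha e^{-c/s}\ \text{ on }U\times U,\qquad|\widehat u_1-\widehat u_2|\le C_ue^{-c/s}\ \text{ on }U. \tag{4}$$

### Construction

Take $c_0$ valid for all four heat systems, and put
$$\epsilon=c_0/400,\qquad\eta=\epsilon/24,\qquad\rho=10\delta/\eta,\qquad S=\{|x'|<a,\ |x_n|<10\delta\}.$$
Here $\delta$ is a small parameter, and $\rho/\delta$ is fixed.

**Proposition 6.** There is $\eta'\in(0,1/10)$ such that, for all small $\delta$, there is a smooth matrix function $K$ on $(0,\delta^2]\times S\times S$ with the following properties. Here $\nabla=\nabla_{x,y}$ and $\delta'=\eta'\delta$.

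**(K1)** $|K|+|\nabla K|\le Cs^{-C}e^{\rho^2/s}$, and $|\mathcal L_{2,x}K|+|\mathcal L'_{1,y}K|\le Cs^{-C}e^{-90\rho^2/s}$.

**(K2)** Let $|x-y|\le20\rho$. If $x\in U$, or $y\in U$, or $|x-y|\ge10\rho$, then $|K|+|\nabla K|\le Cs^{-C}e^{-|x-y|^2/8s}$.

**(K3)** If $u\in\mathcal F$, $|x'|\le a/2$ and $|x_n|\le2\delta'$, then
$$\Big|\widehat u_2(s,x)-\int_{B(x,\delta)}K(s,x,y)\mathbf f_u(y)\,dy\Big|\le C_us^{-C}e^{-\delta^2/50s}.$$

*Proof.* **Extension operators.** Fix an integer $k>n/2+2$. Let $s_0\le4\delta^2$ be dyadic and $I=(-\epsilon s_0,\epsilon s_0)$. Lemma 5 with $h=\epsilon s_0/\rho^2$ gives, for solutions of any of the four systems,
$$\|v(0)\|_{H^k(S)}\le \alpha_0\|v\|_{L^2(I\times U)}+\beta_0\|v\|_{L^2(I\times B)},$$
where $\alpha_0=Cs_0^{-C}e^{\rho^2/4s_0}$ and $\beta_0=Cs_0^{-C}e^{-400\rho^2/s_0}$.

Thus $(\alpha_0v|_{I\times U},\beta_0v)\mapsto v(0)|_S$ is a linear map of norm at most $2$ on a subspace of a Hilbert space. Extend it to the whole space by continuity and orthogonal projection. Its first component yields an operator $O:L^2(I\times U)\to H^k(S)$ such that
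$$\|O\|\le2\alpha_0,\qquad\|v(0)-Ov\|_{H^k(S)}\le2\beta_0\|v\|_{L^2(I\times B)}\quad\text{for solutions }v.$$

We apply $O$ to time translates, writing $(Ov)(s)=O[v(s+\cdot)]$ for $s\in[s_0/4,4s_0]$. Then $O$ commutes with $\partial_s$. In this range $\alpha_0\le Cs^{-C}e^{\rho^2/s}$ and $\beta_0\le Cs^{-C}e^{-100\rho^2/s}$. The Sobolev constants of $S$ are bounded by powers of $\delta^{-1}$, and so are absorbed in $s^{-C}$.

Let $O_x$ be this operator for $\mathcal L_2$, and $O_y$ the one for $\mathcal L_1'$. Define
$$K^{s_0}=O_yH_2\qquad(x\in\mathbb R^n,\ y\in S).$$
It solves $\mathcal L_{2,x}K^{s_0}=0$ exactly, and satisfies the first bound in (K1) for all $x$.

Write $\approx$ for equality up to $O(s^{-C}e^{-90\rho^2/s})$, together with derivatives of order at most two. For small $\delta$, (3) and (4) give, on $S\times S$,
$$O_yH_2\approx O_xO_yH_2\approx O_xO_yH_1\approx O_xH_1 . \tag{5}$$
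The last kernel is annihilated by $\mathcal L'_{1,y}$.

In (5) we may also take $O_x$ from an adjacent dyadic scale. Hence adjacent kernels $K^{s_0}$ agree in the sense of $\approx$ on their common time interval. Define $K$ by gluing them with a dyadic partition of unity in $s$, supported in the intervals $[s_0/2,2s_0]$. This proves (K1). It suffices to prove (K2) and (K3) for $K^{s_0}$ on $[s_0/2,2s_0]$.

**Proof of (K2).** By (4) and (5),
$$K^{s_0}\approx H_1\ \text{ on }U\times S,\qquad K^{s_0}\approx H_2\ \text{ on }S\times(S\cap U). \tag{6}$$
With (3), this covers the first two cases.

Let $10\rho\le|x-y|\le20\rho$. Apply Lemma 5 in $x$ to $K^{s_0}$ and $\nabla_yK^{s_0}$, with $h=\epsilon s/\rho^2$. By (3) and (6), the resulting bound is
$$Cs^{-C}\Big(e^{\rho^2/4s}\big(e^{-(|x-y|-\rho)^2/(5.5s)}+e^{-80\rho^2/s}\big)+e^{-398\rho^2/s}\Big)\le Cs^{-C}e^{-|x-y|^2/8s}.$$

**Proof of (K3).** Call the given point $x_0$. The function
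$$v(s,x)=\widehat u_2(s,x)-\int_{B(x_0,\delta)}K^{s_0}(s,x,y)\mathbf f_u(y)\,dy$$
solves $\mathcal L_2v=0$ and is $O(s^{-C}e^{\rho^2/s})$. By (2), (3), (4) and (6), it is $O(s^{-C}e^{-\delta^2/20s})$ on $U\cap B(x_0,\delta/2)$.

Apply Lemma 5 at $x_0$ with radius $\delta/2$, with $h=\epsilon's/\delta^2$, and with $4\eta'$ in place of $\eta$. First choose $\epsilon'\le\epsilon$ so that $c_0\delta^2/\epsilon'\ge3\rho^2$. Then choose $\eta'$ so that $24\eta'/\epsilon'\le1/100$. Both choices are independent of $\delta$, and (K3) follows. ∎

## 5. A Carleman estimate for a pair of heat operators

We now improve the exponential bound (K1) to a polynomial one, provided the metrics are close. Put
$$z=x-y,\qquad m=\frac{x+y}2,\qquad\theta=m_n-\delta'.$$
Fix an integer $N\ge16$ with $2^N\delta^2\ge100\rho^2$. For $0<\lambda\le4\delta$ define
$$r_\lambda=\frac{\theta+\sqrt{\theta^2+4\lambda^2}}2,\qquad\psi=\psi_\lambda=\delta^2\Big(\frac{r_\lambda}\delta\Big)^N,\qquad\gamma=(\log\psi)'=\frac N{\sqrt{\theta^2+4\lambda^2}}.$$
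For $|\theta|\le4\delta$ and small $\delta$, direct computation gives
$$\gamma\ge\delta^{-1},\qquad\gamma^2\psi\le C,\qquad|\gamma'|\le\gamma^2/16,\qquad|\gamma^{(k)}|\le C_k\gamma^{k+1}, \tag{7}$$
$$\psi_\lambda\ge\max(\theta,\lambda)^{2N},\qquad\psi_\lambda\le\psi_{\lambda'}\le4^N\psi_\lambda\quad(\lambda\le\lambda'\le2\lambda). \tag{8}$$
The closeness hypothesis is that, for a given family of constants $C_\alpha$,
$$|\partial^\alpha(g_1-g_2)(m)|\le C_\alpha\psi_\lambda^{1/2}\qquad(|m'|\le a,\ |\theta|\le4\delta). \tag{$*_\lambda$}$$

Choose a smooth $F$ with $F(k)=k$ for $k\le1$, with $1\le F'\le2\cdot4^N$, and with $F'=2\cdot4^N$ for $k\ge2$. The functions $F_R(k)=RF(k/R)$, $R>0$, form a bounded family in $C^\infty((0,\infty))$. Set
$$\Phi=\Phi_{\lambda,R}=\frac{|z|^2}{8s}-F_R\Big(\frac{\psi_\lambda}s\Big)-\tau\log s,$$
$$\mathcal X=\{0<s<\delta^2,\ |z|<20\rho,\ |m'|<6\sqrt\delta,\ |\theta|<3\delta\}.$$
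Let $L_x=\partial_s-g_2(x)(\partial_x,\partial_x)$ and $L_y=\partial_s-g_1(y)(\partial_y,\partial_y)$.

**Proposition 7.** Given the constants $C_\alpha$, there are $\tau\ge1$ and $C$ such that the following holds for all small $\delta$, all $\lambda$ satisfying $(*_\lambda)$, and all $R>0$:
$$\int e^{2\Phi}(|w|^2+|\nabla w|^2)\le C\delta^2\int e^{2\Phi}(|L_xw|^2+|L_yw|^2),\qquad w\in C_c^\infty(\mathcal X).$$

*Proof.* Put $G_\pm=\frac12(g_2(x)\pm g_1(y))$ and $L_\pm=\frac12(L_y\pm L_x)$. Then
$$L_+=\partial_s-G_+(\partial_z,\partial_z)-\tfrac14G_+(\partial_m,\partial_m)-G_-(\partial_z,\partial_m),$$
$$L_-=G_+(\partial_z,\partial_m)+G_-(\partial_z,\partial_z)+\tfrac14G_-(\partial_m,\partial_m).$$
Write $v=e^\Phi w$ and $L_\pm^\Phi=e^\Phi L_\pm e^{-\Phi}$. Constants in this proof are independent of $\tau$.

**Step 1: the energy estimate.** The spatial quadratic form of $L_+$ is within one percent of $|\xi_z|^2+|\xi_m|^2/4$. By (7),
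$$-\Phi_s\ge\frac{|z|^2}{8s^2}+\frac\tau s-\frac{C\psi}{s^2},\qquad|\nabla_z\Phi|^2=\frac{|z|^2}{16s^2},\qquad|\nabla_m\Phi|^2\le\frac{C\psi}{s^2}.$$
Integrating by parts in $\operatorname{Re}\langle L_+^\Phi v,v\rangle$ therefore gives, for small $\delta$,
$$\mathcal I:=\int|\nabla v|^2+\Big(\frac\tau s+\frac{|z|^2}{s^2}\Big)|v|^2\le C\int s|L_+^\Phi v|^2+C\int\frac\psi{s^2}|v|^2 .$$
For a fixed large $C_1$, the last integral can be absorbed outside the set
$$\mathcal C=\{\tau s\le C_1\psi,\ |z|^2\le C_1\psi\}\cap\mathcal X.$$
Thus
$$\mathcal I\le C\delta^2\int|L_+^\Phi v|^2+C\int_{\mathcal C}\frac\psi{s^2}|v|^2 . \tag{9}$$

**Step 2: rescaling.** Take $(s_0,m_0)$ with $|m_0'|\le6\sqrt\delta$, $|\theta(m_0)|\le3\delta$, $s_0\le\delta^2$ and $\tau s_0\le3C_1\psi_0$. Here $\psi_0,\gamma_0$ are the values at $m_0$. Put
$$h=s_0/\psi_0\le3C_1/\tau,\qquad\mu=\gamma_0\sqrt{\psi_0}\le C,\qquad\beta=h\tau\le3C_1 .$$
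Replace $(s,z,m)$ by $(s_0s,\ \sqrt{\psi_0}\,z,\ m_0+m/\gamma_0)$. In the new variables consider
$$\Omega'=\{1\le s\le2,\ |z|^2\le3C_1,\ |m|\le\tfrac12\}\ \subset\ \Omega=\{\tfrac12<s<3,\ |z|^2<4C_1,\ |m|<1\}.$$
Write $\psi=\psi_0e^{\ell(m_n)}$. By (7), the functions $\ell$ are bounded in $C^\infty$ near $\overline\Omega$, with $e^{|\ell|}\le3$, $\ell'\ge\frac12$ and $|\ell''|\le\ell'^2/16$. Up to a constant, $h\Phi$ equals
$$\varphi=\frac{|z|^2}{8s}-F_{hR}(e^\ell/s)-\beta\log s .$$
Let $Q_+=hs_0L_+^\Phi$ and $Q_-=hs_0\mu^{-1}L_-^\Phi$.

In the old variables, $G_-$ is $\frac12(g_2-g_1)(m)$ plus a smooth function vanishing at $z=0$. So $(*_\lambda)$ shows that $G_-/\mu=O(\gamma_0^{-1})=O(\delta)$ in the new variables, with all derivatives. Also $G_+\to I$ in $C^\infty$ as $\delta\to0$.

We claim that, for $h$ and $\delta$ small enough,
$$h\|f\|_1^2\le C(\|Q_+f\|^2+\|Q_-f\|^2),\qquad f\in C_c^\infty(\Omega). \tag{10}$$
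Suppose not. Then there is a sequence with $h,\delta\to0$, $\|f\|_1=1$ and $\|Q_\pm f\|=o(h^{1/2})$. Pass to a subsequence along which $\mu,\beta,\ell,\varphi$ converge, and keep these names for the limits. We may also assume $F_{hR}\to F_*$, with $F_*'\ge1$. The limiting polynomials, in the sense of Lemma 4, are
$$q_+=\zeta_s-\zeta_z\cdot\zeta_z-\tfrac14\mu^2\,\zeta_m\cdot\zeta_m,\qquad q_-=\zeta_z\cdot\zeta_m ,$$
with bilinear dot products.

We first check that $\|f\|\ge c$. From $\operatorname{Re}\langle Q_+f,f\rangle$ we get
$$\|h\nabla_zf\|^2\le C\|f\|^2+o(1).$$
The second-order coefficients of $Q_-$ are real, so $h^{-1}[Q_-^*,Q_-]$ is a semiclassical differential operator of order two in $(z,m)$. Its limiting symbol is $|\zeta_m|^2/2s+2\varphi_{m_nm_n}|\zeta_{z_n}|^2$, where $\zeta=i\xi-\nabla\varphi$. Since $\langle[Q_-^*,Q_-]f,f\rangle\le\|Q_-f\|^2$, we get
$$\|h\nabla_mf\|^2\le C\|h\nabla_zf\|^2+C\|f\|^2+o(1).$$
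Hence $\|f\|\ge c$, and Lemma 4 supplies a point of $\overline\Omega$ and a covector $\zeta$.

**Step 3: a positive bracket.** At that point put $\kappa=(e^\ell/s)F_*'(e^\ell/s)>0$. Then
$$\operatorname{Re}\zeta_z=-\frac z{4s},\qquad\operatorname{Re}\zeta_m=\kappa\ell'e_n,\qquad\operatorname{Re}\zeta_s=\frac{|z|^2}{8s^2}-\frac{\kappa-\beta}s .$$
The equations $q_-=0$ and $\operatorname{Re}q_+=0$ become
$$\zeta_z\cdot\zeta_m=0,\qquad|\zeta_z|^2=\frac{\kappa-\beta}s+\frac{\mu^2}4\operatorname{Re}(\zeta_m\cdot\zeta_m). \tag{11}$$
Choose the combination $q=cq_++q_-$ with
$$c=\frac{s\ell'\zeta_{z_n}}{1+\frac12s\ell'\mu^2\zeta_{m_n}} .$$
The denominator has real part $1+\omega/2$, where $\omega=s\kappa\mu^2\ell'^2\ge0$. In the coordinates $(s,z,m)$,
$$Z:=q'(\zeta)=\big(c,\ \ \zeta_m-2c\zeta_z,\ \ \zeta_z-\tfrac12c\mu^2\zeta_m\big).$$
Our choice of $c$ gives
$$c=s\ell'Z_{m_n},\qquad|Z_{m_n}|\le\frac{|\zeta_z|}{1+\omega/2}.$$
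In particular $Z$ annihilates $\ell-\log s$, so $F_*''$ does not enter $\varphi''(Z,\overline Z)$.

The Hessian of $|z|^2/8s$, evaluated on $(Z,\overline Z)$, is
$$\frac{|Z_z-cz/s|^2}{4s}=\frac{|\zeta_m+2c\overline{\zeta_z}|^2}{4s}=\frac{|\zeta_m|^2+4|c|^2|\zeta_z|^2}{4s},$$
by the first equation in (11). The other two terms of $\varphi$ contribute $-(\kappa-\beta)|c|^2/s^2-\kappa\ell''|Z_{m_n}|^2$. By the second equation in (11),
$$\varphi''(Z,\overline Z)=\frac{|\zeta_m|^2+\mu^2|c|^2\operatorname{Re}(\zeta_m\cdot\zeta_m)}{4s}-\kappa\ell''|Z_{m_n}|^2 . \tag{12}$$

Since $\operatorname{Re}(\zeta_m\cdot\zeta_m)\le\kappa^2\ell'^2$, (11) gives $|\zeta_z|^2\le(\kappa/s)(1+\omega/4)$. Hence $|Z_{m_n}|^2\le\kappa/s$.

If $\operatorname{Re}(\zeta_m\cdot\zeta_m)<0$, then $|\zeta_z|^2\le\kappa/s$, and so
$$\mu^2|c|^2\le\frac{\omega}{(1+\omega/2)^2}\le\frac12 .$$
Whatever the sign of $\operatorname{Re}(\zeta_m\cdot\zeta_m)$, (12) therefore yields
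$$\varphi''(Z,\overline Z)\ge\frac{|\zeta_m|^2}{8s}-\frac{\kappa^2\ell'^2}{16s}\ge\frac{\kappa^2\ell'^2}{16s}>0 .$$
This contradicts Lemma 4 and proves (10).

**Step 4: patching.** Take $\chi,\chi_1\in C_c^\infty(\Omega)$ with $\chi=1$ on $\Omega'$ and $\chi_1=1$ near $\operatorname{supp}\chi$. Let $\Pi=\chi_1\langle hD_{z,m}\rangle^{-1}\chi$. By semiclassical calculus,
$$\|[Q_\pm,\Pi]v\|\le Ch\|v\|_{L^2(\Omega)},\qquad\|\Pi v\|_1\ge\|\chi v\|-Ch\|v\|_{L^2(\Omega)}.$$
For large $\tau$, $h$ is small and (10) applies to $\Pi v$. It gives
$$\|v\|^2_{L^2(\Omega')}\le Ch^{-1}\sum_\pm\|Q_\pm v\|^2_{L^2(\Omega)}+Ch\|v\|^2_{L^2(\Omega)} .$$
Return to the old variables and multiply by $\psi_0/s_0^2=(hs_0)^{-1}$. Since $s_0\le\delta^2$ and $s_0\mu^{-2}=h\gamma_0^{-2}\le\delta^2$,
$$\int_{\Omega'}\frac\psi{s^2}|v|^2\le C\delta^2\sum_\pm\int_\Omega|L_\pm^\Phi v|^2+C\int_\Omega\frac{|v|^2}s .$$

The function $1/\gamma$ is $\frac1{16}$-Lipschitz. So $\mathcal C$ can be covered by such sets $\Omega'$, with dyadic $s_0$, in such a way that the sets $\Omega$ have bounded overlap. Summing and using (9),
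$$\mathcal I\le C\delta^2\sum_\pm\int|L_\pm^\Phi v|^2+\frac C\tau\,\mathcal I,$$
and $\int\psi s^{-2}|v|^2$ is bounded by $C\mathcal I$ plus the same right side. Fix $\tau$ large and absorb the last term. The proposition follows because $|\nabla\Phi|^2\le C(|z|^2+\psi)/s^2$. ∎

Let $\chi$ be a product of standard cutoffs that vanishes, for $s>0$, outside $\mathcal X\cap\{x_n,y_n>-2\delta\}$. Choose it equal to one where
$$s\le\delta^2/2,\quad|z|\le10\rho,\quad|m'|\le5\sqrt\delta,\quad\theta\le2\delta,\quad x_n,y_n\ge-\delta .$$
On its support $x,y\in S$. Put $\Phi_\lambda=(|z|^2/8-\psi_\lambda)/s-\tau\log s$.

**Corollary 8.** Given the constants $C_\alpha$, there are $C,C_*$ such that, for small $\delta$, $(*_\lambda)$ implies
$$\|e^{\Phi_\lambda}\chi K\|_{L^2}\le C\lambda^{-C_*}.$$

*Proof.* For small $\delta$, Proposition 7 also holds for matrix functions with $\mathcal L_{2,x},\mathcal L'_{1,y}$ in place of $L_x,L_y$, since first-order terms are absorbed. We claim that
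$$e^{\Phi_\lambda}\big(|\mathcal L_{2,x}(\chi K)|+|\mathcal L'_{1,y}(\chi K)|\big)\le Cs^{-C}e^{-\psi_\lambda/4s}\le C\lambda^{-C_*}. \tag{13}$$
The second inequality follows from (8). For the first, note that $|z|^2/8\le50\rho^2$. So (K1) bounds the terms in which $\chi$ is not differentiated. The other terms are supported in the following regions.

- Where $s\ge\delta^2/2$, use (K1) and $\rho^2/s\le C$.
- Where $\theta\ge2\delta$, use (K1) and $\psi_\lambda\ge100\rho^2$.
- Where $|z|\ge10\rho$, or $x_n\le-\delta$, or $y_n\le-\delta$, use (K2).
- Where $|m'|\ge5\sqrt\delta$, we have $|x'|^2\ge16\delta>x_n$. So $x\in U$, and (K2) applies.

It remains to justify applying Proposition 7 up to $s=0$. The norm in the statement is finite for $\lambda=4\delta$, since then $\psi_\lambda\ge100\rho^2$ on $\mathcal X$.

Suppose it is finite for $\lambda'$, and that $(*_\lambda)$ holds with $\lambda'/2\le\lambda\le\lambda'$. By (8) and the choice of $F$,
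$$e^{\Phi_{\lambda,R}}\le C_R\,e^{\Phi_{\lambda'}}e^{-\psi_{\lambda'}/s}.$$
So we can cut off $\chi K$ near $s=0$, apply Proposition 7, and remove the cutoff, whose error tends to zero. As $\Phi_{\lambda,R}\le\Phi_\lambda$, (13) gives $\|e^{\Phi_{\lambda,R}}\chi K\|\le C\lambda^{-C_*}$ uniformly in $R$. Let $R\to\infty$ and use Fatou's lemma.

The resulting bound does not involve the size of the norm at $\lambda'$. Since $(*_\lambda)$ implies $(*_{\lambda'})$ for all $\lambda'\ge\lambda$, finitely many such steps prove the corollary. ∎

## 6. Proof of Theorem 3

For $0\le\sigma\le a$ let $\mathcal B(\sigma)=\{|x'|\le2a,\ -a\le x_n\le\sigma\}\subset B$. Interpolation inequalities hold uniformly on these cylinders. In particular
$$\sup_{\mathcal B(\sigma)}|\partial^\alpha(g_1-g_2)|\le C_\alpha\sup_{\mathcal B(\sigma)}|g_1-g_2|^{1/2}. \tag{14}$$
Use these constants $C_\alpha$ in §5. This fixes $C_*$. Then fix an integer $J\ge C_*+1+4N$.

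### A candidate intertwining operator

For $u\in\mathcal F$ let
$$\pi_xu=\big(\partial_t^i\partial_x^\alpha u_1(0,x)\big)_{i\le1,\ i+|\alpha|\le J}.$$
By (H2) and compactness, there is one finite-dimensional subspace of $\mathcal F$ on which $\pi_x$ is onto for every $x\in\overline B$. Choose a right inverse $\iota_x$ with values in this subspace, smooth in $x$. The formula
$$(\mathcal Au_1)(0,x)=(\iota_x\pi_xu)_2(0,x)$$
defines a differential operator $\mathcal A$ on $B$ with smooth time-independent matrix coefficients. It has order at most $J$, and order at most one in $t$. On $U$ it is the identity. Write $\mathcal A=I+\mathcal D$.

Let $\mathcal E(x)$ be the vector of all coefficients of $\mathcal D$ and of $P_2-P_1$. It is smooth, independent of $\delta$ and $\lambda$, and zero on $U$. Consider the statement
$$\sup_{\mathcal B(\delta'+\theta)}|\mathcal E|\le\theta^{2N}\qquad\text{for all }\theta\in[\lambda,4\delta]. \tag{$I_\lambda$}$$
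As $\mathcal E$ vanishes to infinite order on $x_n=0$, $(I_{\delta^2})$ holds for small $\delta$.

We shall prove that, for small $\delta$, $(I_\lambda)$ implies $(I_{\lambda/2})$ for every $\lambda\le\delta^2$. It then follows that $\mathcal E=0$ on $\mathcal B(\delta')$. This is a neighborhood of $0$, so the theorem follows.

Assume $(I_\lambda)$ with $\lambda\le\delta^2$, and put $\mathcal B_\lambda=\mathcal B(\delta'+\lambda)$. Call a fixed smooth function *negligible* if, for every $\varepsilon>0$, it is $O(\lambda^{4N-\varepsilon})$ on $\mathcal B_\lambda$, uniformly over all such $\delta,\lambda$. Interpolation with fixed high derivative norms shows that:

- a function whose $L^2(\mathcal B_\lambda)$ norm is $O(\lambda^{4N})$ is negligible;
- derivatives of negligible functions are negligible;
- a product of two components of $\mathcal E$, or of their derivatives, is negligible.

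It suffices to show that $\mathcal E$ is negligible, because $C\lambda^{4N-1}\le(\lambda/2)^{2N}$ for small $\delta$.

### Step 1: $(u_2-\mathcal Au_1)|_{t=0}$ is negligible for every $u\in\mathcal F$

This function vanishes on $U$. Let $x\in\mathcal B_\lambda\setminus U$, so that $|x'|^2\le x_n\le2\delta'$. Put $u^x=u-\iota_x\pi_xu$. These pairs lie in a bounded subset of a finite-dimensional space, and
$$u_2^x(0,x)=(u_2-\mathcal Au_1)(0,x),\qquad|\mathbf f_{u^x}(y)|\le C|x-y|^J .$$

Let $|x-y|<\delta$ and $\lambda^2\le s\le2\lambda^2$. Then $\chi=1$, and $r_\lambda\le2\lambda+|z|/2\le3\delta/4$. Hence
$$\psi_\lambda\le r_\lambda^2/16\le\lambda^2+|z|^2/16,\qquad\Phi_\lambda\ge\frac{|z|^2}{16s}-1.$$
Also $\delta^2/s\ge1/(2\lambda)$. So (K3) and the Cauchy–Schwarz inequality give
$$|\widehat{u_2^x}(s,x)|\le C\lambda^J\big(1+\|(e^{\Phi_\lambda}\chi K)(s,x,\cdot)\|_{L^2}\big).$$
Taylor's formula in $s$, and the equivalence of norms on polynomials of degree less than $J$, give
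$$|u_2^x(0,x)|^2\le C\lambda^{-2}\int_{\lambda^2}^{2\lambda^2}|\widehat{u_2^x}(s,x)|^2\,ds+C\lambda^{4J}.$$
By $(I_\lambda)$, (14) and (8), hypothesis $(*_\lambda)$ holds. Integrating in $x$ and using Corollary 8, we obtain
$$\|(u_2-\mathcal Au_1)(0,\cdot)\|_{L^2(\mathcal B_\lambda)}\le C\lambda^{J-1-C_*}\le C\lambda^{4N}.$$

### Step 2: an approximate operator identity

Apply Step 1 to $u$, $\partial_tu$ and $\partial_t^2u$. Since $P_2u_2=0$, the function $(P_2\mathcal Au_1)|_{t=0}$ is negligible.

Any time-independent differential operator $\mathcal Q$ can be written uniquely as $\mathcal Q'P_1+\operatorname{red}\mathcal Q$, with $\operatorname{red}\mathcal Q$ of order at most one in $t$. Reduction does not increase the total order. By (H2), applied to jets of order $J+2$, the coefficients of $\operatorname{red}(P_2\mathcal A)$ are negligible. Now
$$P_2\mathcal A=\mathcal AP_1+[P_1,\mathcal D]+(P_2-P_1)+(P_2-P_1)\mathcal D,$$
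and the last term is quadratic in $\mathcal E$. Therefore
$$\operatorname{red}[P_1,\mathcal D]+(P_2-P_1)\quad\text{has negligible coefficients.} \tag{15}$$

### Step 3: $\mathcal D$ is negligible

Form symbols by the substitution $(\partial_t,\partial_x)\mapsto(\xi_0,\xi)$. Let $p=\xi_0^2-g_1(\xi,\xi)$, and let $p_1$ be the part of degree one of the symbol of $P_1$. Let $D_k$ be the part of degree $k$ of the symbol of $\mathcal D$. Put $\Sigma=\{\xi_0=\pm1,\ g_1(\xi,\xi)=1\}$.

*Transport principle.* Let $D$ be a matrix polynomial symbol, homogeneous in $(\xi_0,\xi)$, of degree at most one in $\xi_0$, and zero over $U$. If $\{p,D\}+[p_1,D]$ is negligible uniformly on $\Sigma$, then the coefficients of $D$ are negligible.

To prove this, take $x\in\mathcal B_\lambda\setminus U$ and a point of $\Sigma$ over $x$ with $\xi$ within angle $\pi/4$ of $e_n$. Along the Hamilton curve of $p$ we have $\dot x=-2g_1\xi$. So $x_n$ decreases, and the curve reaches $U$ in time $O(\delta)$ without leaving $\mathcal B_\lambda$. Gronwall's inequality shows that $D$ is negligible at the starting point. Its values for both signs of $\xi_0$ and an open cone of $\xi$ control its coefficients. This proves the principle.

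Let $k\ge2$, and suppose $D_l$ is negligible for all $l>k$. Discard these terms from (15). On $\Sigma$, the part of degree $k+1$ of what remains is $\{p,D_k\}+[p_1,D_k]$. So $D_k$ is negligible. By descending induction from $k=J$, this holds for all $k\ge2$.

The part of degree two now shows that
$$\{p,D_1\}+[p_1,D_1]-(g_2-g_1)(\xi,\xi)\,I \tag{16}$$
is negligible on $\Sigma$. Write
$$D_1=D_1^\circ+\big(\alpha\xi_0+(X+iY)\cdot\xi\big)I,$$
with $D_1^\circ$ trace-free, $\alpha$ a complex function, and $X,Y$ real vector fields. We separate (16) into parts.

- Its trace-free part is $\{p,D_1^\circ\}+[p_1,D_1^\circ]$.
- The part of its normalized trace that is odd in $\xi_0$ is $\{p,\alpha\xi_0\}$.
- The imaginary part of the rest of its normalized trace is $\{p,Y\cdot\xi\}$, because the metrics are real.

By the transport principle, $D_1^\circ$, $\alpha$ and $Y$ are negligible. So $\mathcal D=X\cdot\partial_x+D_0$ up to negligible coefficients.

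Finally use (H3). Step 1 applied to $u^l$ shows that $D_0e_l$ is negligible for every $l$. Step 1 applied to $w^l$ then shows that the derivative along $X$ of each coordinate function in (H3) is negligible. Hence $X$ is negligible.

Thus $\mathcal D$ is negligible, and by (15) so is $P_2-P_1$. This proves Theorem 3. ∎

## 7. Proof of Theorem 2

We may assume $T<\infty$. Choose an open $\mathcal U'\Subset\mathcal U$ with $\max_{M_1}\operatorname{dist}(\cdot,\mathcal U')<T/2$. For $f\in C_c^\infty((-T/2,T/2)\times\mathcal U';E)$ put
$$u_j^f(t)=\int_{\mathbb R} W_j(t-t')f(t')\,dt'.$$
These are smooth solutions of $P_ju=0$. They vanish on $\partial M_j$ and agree on $(-T/2,T/2)\times\mathcal U$.

**Jets.** *At any finite set of points of $M_j^\circ$ at distance less than $T/2$ from $\mathcal U'$, the Cauchy data of the $u_j^f$ at $t=0$ realize all finite jets.*

Indeed, suppose distributions $\phi_0,\phi_1$ supported at these points satisfy $\langle\phi_0,u_j^f(0)\rangle+\langle\phi_1,\partial_tu_j^f(0)\rangle=0$ for all $f$. Then
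$$w(t)=W_j(t)^{\mathsf T}\phi_0+W_j'(t)^{\mathsf T}\phi_1$$
solves the transposed equation and vanishes on $(-T/2,T/2)\times\mathcal U'$. By (UC) it vanishes near the points for small $|t|$. Since $w(0)=\phi_1$ and $w'(0)=\phi_0-b_j^{\mathsf T}\phi_1$, both distributions vanish.

**The matched set.** Let $\mathcal O$ be the set of points of $M_1^\circ$ near which there is an isomorphism $\Psi$ from $P_1$ to $P_2$, onto an open subset of $M_2^\circ$, that takes $u_1^f(0)$ to $u_2^f(0)$ for all $f$. It is open and contains $\mathcal U$.

The values $u_1^f(0,x)$ span each interior fibre. So, by finite speed of propagation, image points of $\Psi$ are at distance less than $T/2$ from $\mathcal U'$. The jet statement for two points of $M_2$ shows that the local maps $\Psi$ agree on overlaps. For two points of $M_1$, it shows that the resulting map on $\mathcal O$ is injective.

Since $\Psi$ preserves the connections, its fibre maps and their inverses are uniformly bounded along paths in $\mathcal O$ of bounded length that start in $\mathcal U'$.

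**We have $\mathcal O=M_1^\circ$.** Fix $x_*\in M_1^\circ$. Choose a complete metric $\tilde g\ge g_1$ on $M_1^\circ$ that equals $g_1$ along an interior path of length less than $T/2$ from $\mathcal U'$ to $x_*$. The sets $\Omega_r=\{\operatorname{dist}_{\tilde g}(\cdot,\mathcal U')<r\}$ are relatively compact in $M_1^\circ$.

Let $r>0$ be the supremum of the radii with $\Omega_r\subset\mathcal O$. If $r\ge T/2$, then $x_*\in\mathcal O$. Suppose $r<T/2$. By compactness, we reach a contradiction once we show that every $p\in\partial\Omega_r$ lies in $\mathcal O$.

Identify $\Omega_r$ with its image under $\Psi$. By (UC),
$$u_1^f=u_2^f\quad\text{on }\{|t|<T/2-r\}\times\Omega_r. \tag{17}$$
Apply (UC) to $W_1-W_2$, first in $x$ and then, for the transposed equation, in $y$. This gives
$$W_1=W_2\quad\text{on }\{|t|<T-2r\}\times\Omega_r\times\Omega_r. \tag{18}$$

A small $\tilde g$-ball, centered on a minimizing geodesic from $\overline{\mathcal U'}$ to $p$, lies in $\Omega_r$ and has $p$ on its smooth boundary. Inside it there are arbitrarily small $g_1$-balls $B_0$ with $p\in\partial B_0$. As $x\to p$ in $B_0$, $\Psi(x)$ converges to a point $p_2\in M_2$. This point is interior. Otherwise all $u_2^f(0,p_2)$ would vanish, and hence so would all $u_1^f(0,p)$.

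If $B_0$ is small, exponential maps and radial parallel transport from its center extend $\Psi|_{B_0}$ to a smooth bundle isomorphism over a larger ball. So the two operators can be regarded as acting on one neighborhood of $p$, and they agree on $B_0$.

We now normalize. By the jet statement, choose sources $f^1,\dots,f^d$ such that the $u_1^{f^l}(0)$ form a frame near $p$. On $M_j$ use the frame $u_j^{f^l}(0)$. Next choose $n$ sources such that the real parts of the first components of the corresponding $u_1^f(0)$ are coordinates near $p$. On $M_j$ use the coordinates defined in this way by $u_j^f(0)$.

The frames and functions for $j=1,2$ agree on $B_0$, so they have the same jets at $p$. They are therefore a frame and a coordinate system for $j=2$ as well. After a further common change of coordinates, $p$ and $p_2$ are at $0$, $g_j(0)=I$, and $B_0=\{x_n<|x'|^2\}$ near $0$.

For small $a$, modify the coefficients and cut off the Cauchy data outside $\{|x|\le8a\}$, so as to be in the setting of §2. Take $t_1=\min(a,T/2-r)$. Finite speed, (17), (18) and the jet statement give (H1)–(H3).

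By Theorem 3, $P_1=P_2$ near $0$ in these frames and coordinates. By (17) and (UC), $u_1^f(0)=u_2^f(0)$ on a neighborhood of $0$ independent of $f$. Thus $p\in\mathcal O$.

**Surjectivity and the boundary.** The image of $\Psi$ is open in $M_2^\circ$. Suppose $\Psi(x_k)\to y\in M_2^\circ$, and pass to a subsequence with $x_k\to x\in M_1$. Then
$$\operatorname{dist}(y,\mathcal U')\le\max_{M_1}\operatorname{dist}(\cdot,\mathcal U')<T/2.$$
If $x\in\partial M_1$, the bound on the fibre maps gives $u_2^f(0,y)=0$ for all $f$, contradicting the jet statement. So the image is also closed, and it is all of $M_2^\circ$.

An isometry of the interiors preserves the distance to the boundary, and hence the normal geodesics. In boundary normal coordinates, and in frames parallel along the normals, $\Psi$ is independent of the normal variable. It therefore extends smoothly to the boundary, as does its inverse. ∎

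## 8. Proof of Theorem 1

**Reduction to (c).** Case (a) is contained in (c).

Let $\mathcal N_j(k)$ be the Dirichlet-to-Neumann map on $\Gamma$ of $A_j+kb_j+k^2$. By analytic Fredholm theory it is meromorphic in $k\in\mathbb C$. Let $f=\chi(t)f_0(x)$, and let $\tilde\chi$ be the Laplace transform of $\chi$. For large $k>0$, the Laplace transforms of $\Lambda^\infty_{P_j}f$ and $\Lambda^\infty_{\check P_j}f$ are $\tilde\chi(k)\mathcal N_j(k)f_0$ and $\tilde\chi(k)\mathcal N_j(-k)f_0$.

So (b) gives $\mathcal N_1=\mathcal N_2$ identically, and this gives (c). Assume (c) from now on.

**Boundary jets.** Take $\chi\ge0$ nonzero and supported in $(0,T/2)$. The two Neumann traces agree for $t<T$. So, for some $k_0$,
$$\|(\mathcal N_1(k)-\mathcal N_2(k))f_0\|_{L^2}\le Ce^{-ck}\|f_0\|_{C^{k_0}}\qquad(k\to+\infty). \tag{19}$$

Use boundary normal coordinates, and extend a common frame on $\Gamma$ by parallel transport along the normals. Write $\nabla=d+\omega$, and let $g$ now denote the inverse tangential metric. Then
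$$A+kb+k^2=-\partial_n^2-\varkappa\,\partial_n+Q,\qquad\varkappa=-\tfrac12\partial_n\log\det g,$$
with $Q$ tangential.

We use the standard factorization of [LU], with $k$ as an additional covariable. It shows that $\mathcal N(k)$ is a pseudodifferential operator with parameter. Its symbol is the value at $x_n=0$ of the formal solution $R\sim\sum_{l\ge0}r_{1-l}$ of
$$R^2=Q+\partial_nR+\varkappa R,\qquad r_1=r=\sqrt{k^2+g(\xi,\xi)}.$$
Testing (19) on $f_0=\phi(x')e^{ikx'\cdot\xi}$ shows that the two symbols agree. In particular the boundary metrics agree.

Give weight $l$ to $\partial_n^lg$, $\partial_n^{l-1}\omega$, $\partial_n^{l-1}b$ and $\partial_n^{l-2}V$. For $l\ge1$, induction in the Riccati equation gives
$$(2r)^{l+1}r_{1-l}=(\partial_n^lg)(\xi,\xi)+2r\big(k\,\partial_n^{l-1}b-2i\,g(\xi,\partial_n^{l-1}\omega)\big)+4r^2\big(\tfrac12\partial_n^{l-1}\varkappa+\partial_n^{l-2}V\big)+\cdots.$$
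The omitted terms involve only quantities of lower weight and their tangential derivatives. The term with $V$ is absent for $l=1$.

Suppose the quantities of weight less than $l$ agree, and subtract the two formulas. Since $n\ge2$, $r$ is not a rational function of $(\xi,k)$. So the difference of the middle terms vanishes separately, which identifies $\partial_n^{l-1}b$ and $\partial_n^{l-1}\omega$. The coefficient of $k^2$ identifies the last bracket. What remains identifies $\partial_n^lg$, hence $\partial_n^{l-1}\varkappa$, and hence $\partial_n^{l-2}V$. Thus all jets of the coefficients agree on $\Gamma$.

**A common cap.** Choose a small $\phi\in C_c^\infty(\Gamma)$, $\phi\ge0$, such that $\max_{M_1}\operatorname{dist}(\cdot,\{\phi>0\})<T/2$. Enlarge both manifolds by moving the boundary to $x_n=-\phi(x')$, and put $\mathcal U=\{-\phi(x')<x_n<0\}$. Since the jets agree, one extension of the coefficients to the cap is smooth for both operators.

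Solve the first enlarged problem with a source in $C_c^\infty((0,T)\times\mathcal U)$ and zero initial and boundary data. The trace of the solution on $\partial M_1$ is supported over $\operatorname{supp}\phi$. Replace the solution inside $M_1$ by the solution on $M_2$ with the same trace. The Neumann traces agree on $\Gamma$ for $t<T$, so the result solves the second enlarged problem with the same source.

Hence $W_1(t)=W_2(t)$ on $\mathcal U\times\mathcal U$ for $0\le t<T$. The same argument for $\check P_j$, whose propagator is $-W_j(-t)$, covers $-T<t\le0$.

Theorem 2 gives an isomorphism of the enlarged operators that is the identity on the cap. It restricts to an isomorphism from $P_1$ to $P_2$ that is the identity over $\{\phi>0\}$.

Two isomorphisms that agree over an open part of the boundary coincide, since they are isometries and preserve the connections. Letting $\{\phi>0\}$ exhaust $\Gamma$ therefore shows that this isomorphism is the identity over all of $\Gamma$. ∎
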